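\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hess}{Hess}

\title[Ruled wrappings and tameness]{Ruled wrappings and a sharp curvature condition for tameness of $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h$ be a positive non-increasing function. We show that the curvature bound $K\le -h(d(o,\cdot))$ forces complete $3$--manifolds with finitely generated fundamental group to be topologically tame if and only if $\int_0^\infty r\,h(r)\,dr$ diverges. In particular, Marden's Tameness Conjecture holds for $K\le -1$, with no lower curvature bound, and fails for $-1\le K<0$.
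\end{abstract}

\maketitle

Marden's Tameness Conjecture, proved by Agol \cite{ag} and by Calegari and Gabai \cite{cg}, says that a complete hyperbolic $3$--manifold with finitely generated fundamental group is topologically tame. Soma \cite{so} simplified the proof by means of ruled wrappings, which are surfaces pulled tight in the complement of a geodesic link. Bowditch \cite{bow} then extended the theorem to all complete metrics of pinched negative curvature. To our knowledge, this is the weakest curvature hypothesis known to imply tameness.

Some geometry is needed, since there are non-tame manifolds with finitely generated fundamental group which are covered by $\R^3$; see \cite{st,fg}. Belegradek \cite[Question 2.6]{bel} asked whether sectional curvature $K\le 0$ is enough, and noted that the question is also open for $K\le -1$ and for $-1\le K\le 0$. We answer all three questions by finding the exact rate at which the curvature may decay.

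\begin{theorem}\label{main}
For a non-increasing function $h\colon[0,\infty)\to(0,\infty)$, the following conditions are equivalent.
\begin{enumerate}[\rm (i)]
\item $\displaystyle\int_0^\infty r\,h(r)\,dr=\infty$.
\item Every complete Riemannian $3$--manifold $M$ with finitely generated fundamental group which satisfies, for some $o\in M$,
\begin{equation}\label{curv}
K\le -h(d(o,x))\quad\text{on all tangent planes at all }x\in M
\end{equation}
is topologically tame.
\end{enumerate}
When {\rm (i)} fails, the counterexample to {\rm (ii)} can be taken to be orientable and of bounded curvature.
\end{theorem}

Here \emph{topologically tame} means homeomorphic to the interior of a compact manifold. No assumption is made on parabolic elements. For example, the theorem gives tameness for $h(r)=(1+r)^{-2}$ and a counterexample for $h(r)=(1+r)^{-2-\e}$.

\begin{cor}
Every complete $3$--manifold with $K\le -1$ and finitely generated fundamental group is topologically tame. There is a complete $3$--manifold with $-1\le K<0$ and finitely generated fundamental group which is not.
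\end{cor}

Sections \ref{S1}--\ref{S4} prove that (i) implies (ii). We follow \cite{ag,cg,so} in taking the covering of a drilled manifold associated with a compact core. Straightening surfaces in a $\CAT(0)$ completion is Soma's idea, and the use of balanced graphs in place of links comes from Bowditch. The division into an exhaustion step and a product step, and the tightening of a compressible loop in the latter, follow Souto \cite{sou} and Bowditch. These works depend on the Margulis Lemma, which is not available here. We use instead a weighted area bound, Proposition \ref{wrap}, which takes the place of \cite[Theorem 0.1]{so}.

Section \ref{S5} constructs the counterexamples. The starting point is a fibered Dehn filling whose core curves are knotted with respect to the fibration. Norm-reducing fillings are studied by Baker and Taylor \cite{bt}. The fact that a cohomology class can be much larger on short core curves than on the thick part is used, for another purpose, by Rudd \cite{ru}.

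\section{Completion of certain branched metrics}\label{S1}

Until the end of Section \ref{S4}, $M$ is a complete $3$--manifold satisfying \eqref{curv}, the integral in (i) diverges, and $\Gamma=\pi_1(M)$ is finitely generated. Let $X$ be the universal cover, $\rho=d(o,\cdot)$ and $B_r=\{\rho<r\}$. We also write $\rho$ for its pullback to any space mapping to $M$.

By Tucker \cite{tu}, a $P^2$--irreducible open $3$--manifold is tame if and only if the components of the complement of each compact polyhedron have finitely generated fundamental groups. This property descends from a double cover, so we assume that $M$ is orientable.

The divergence of the integral makes $X$ a visibility manifold. We use the following results of Eberlein and O'Neill \cite{eo} on a subgroup $H$ of $\Gamma$ and its limit set $\Lambda(H)\subset\partial X$.
\begin{enumerate}[\rm (V1)]
\item $H$ acts freely and properly discontinuously on $X\cup(\partial X\setminus\Lambda(H))$.
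\item If $\Lambda(H)$ has more than one point, then $H$ contains an \emph{axial} element, that is, one represented by a closed geodesic.
\item If $\Lambda(H)$ is a single point, then $H$ preserves the horospheres centered there.
\end{enumerate}
So if $\Gamma$ has no axial element, $M$ is the product of $\R$ and a surface with finitely generated fundamental group. If $\Gamma$ is generated by one axial element, $M$ is an open solid torus. We may therefore assume that $M$ is noncompact, and that $\Gamma$ is not cyclic and contains an axial element.

\begin{definition}
A \emph{balanced graph} $\Delta\subset M$ is a connected union of finitely many geodesic segments and proper geodesic rays, meeting only at end points, such that at no vertex do the directions of $\Delta$ lie in an open hemisphere.

A local isometry $p\colon Y\to M$ from a connected manifold is a \emph{partial covering} rel.\ $\Delta$ if it is a covering over $M\setminus\Delta$ and, for each small ball $B$ about a point of $\Delta$, every component of $p^{-1}(B)$ either maps homeomorphically onto $B$ or covers $B\setminus\Delta$. We write $\overline Y$ for the metric completion of $Y$, and $\widehat Y$ for that of its universal cover. Points of the universal cover are called \emph{regular}.
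\end{definition}

\begin{lemma}\label{extend}
Every finite connected graph $G\subset M$ with geodesic edges lies in a balanced graph which has either no rays or at least three.
\end{lemma}

\begin{proof}
At a lift $v\in X$ of each vertex, take four rays in the directions of the vertices of a regular tetrahedron. If such a ray ends in $\Lambda(\Gamma)$, replace it by a segment from $v$ to a point of $\Gamma v$ in nearly the same direction. Perturb the other rays so that their end points are pairwise inequivalent points of the open set $\partial X\setminus\Lambda(\Gamma)$. If there are any such rays, add more until there are at least three.

By (V1), the rays project to proper rays which are eventually embedded and disjoint. Add all these projections to $G$ and subdivide at the intersections. Each new vertex is interior to a geodesic, so the result is balanced.
\end{proof}

\begin{lemma}\label{cat}
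For a partial covering $Y$, the space $\widehat Y$ is $\CAT(0)$, and each $y\in\widehat Y$ has a $\CAT(-h(\rho(y)+1))$ neighborhood. An equivariant map to $\widehat Y$ from a complex with a free cocompact action can be approximated by equivariant maps to the regular part, rel.\ any invariant subcomplex already mapped there. In particular, $Y$ is aspherical.
\end{lemma}

\begin{proof}
Let $P\subset S^2$ be a finite set contained in no open hemisphere, and $L$ the completed universal cover of $S^2\setminus P$. By \cite[Theorem II.5.4]{bh}, the spherical complex $L$ is $\CAT(1)$ unless it has a closed local geodesic shorter than $2\pi$. Such a curve would project into an open hemisphere $O$. Since $P\not\subset O$, the inclusion $O\setminus P\to S^2\setminus P$ is $\pi_1$--injective. So the curve would lie in the completed universal cover of $O\setminus P$. Central projection preserves segments and the property that an angle is at least $\pi$. It would thus give a closed local geodesic in the completed universal cover of a punctured Euclidean plane, which is $\CAT(0)$. Hence $L$ is $\CAT(1)$, and the cone over it is $\CAT(0)$.

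Allcock \cite[Theorem 5.1]{al} proved the following. Remove from a complete manifold with $K\le\kappa$ a set which is locally a finite union of totally geodesic submanifolds of codimension two. Then the completion of a covering of what remains is locally $\CAT(\kappa)$, provided that its tangent cones are $\CAT(0)$.

Let $q\in\Delta$ and $\kappa=-h(\rho(q)+1)$. Divide the metric of a small ball $B$ about $q$ by $w(r)^2$, where $r=d(q,\cdot)$ and $w$ is concave, equal to $1$ near $0$, and zero on $\partial B$. The new metric is complete, and radial lines are still geodesics. Its curvature on a plane $\Pi$ is
\[
w^2K+w\operatorname{tr}_\Pi\Hess w-|\nabla w|^2\le w^2\kappa-(1-w)/r^2\le\kappa .
\]
Remove the full lines through $q$ which extend the edges of $\Delta$, and apply Allcock's theorem to the covering restricted from the universal cover of $B\setminus\Delta$. The tangent cones are copies of $\R^3$ or cones over spaces $L$ as above. So the completed universal cover of $B\setminus\Delta$ is $\CAT(\kappa)$ near its center.

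Now $\overline Y$ is covered by quotients of these local models and of balls in $X$. These charts define a connected, complete, Hausdorff groupoid of local isometries of nonpositive curvature. By the Developability Theorem \cite[Theorem III.$\mathcal G$.2.15]{bh}, it comes from a group acting on a complete $\CAT(0)$ space with the same local models. Every point of this space has arbitrarily small neighborhoods whose regular parts are nonempty and contractible. The approximation property follows by induction over skeleta. Hence the regular part is contractible, so it is the universal cover of $Y$, and the space is $\widehat Y$.
\end{proof}

\section{Ruled wrappings of bounded weighted area}\label{S2}

Let $Y$ be a partial covering. Let $S$ be a closed connected orientable surface with a finite set $V$ of marked points, with $|V|\ge3$ if $S$ is a sphere. Set $S^\circ=S\setminus V$, and let $\tilde S$ be the universal cover of $S^\circ$ with the points over $V$ added.

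A map $f_0\colon S\to\overline Y$ with $f_0(S^\circ)\subset Y$ lifts to an equivariant map $\tilde S\to\widehat Y$. As in \cite{so}, we allow only maps and homotopies which have such lifts. If $V=\emptyset$, fix an essential simple loop $a\subset S$, and let $|a|$ be the infimum of its displacement on $\widehat Y$.

\begin{prop}\label{wrap}
For any $\eta>0$, there are a map $f$ homotopic to $f_0$ rel.\ $V$ and a piecewise Riemannian metric on $S$ satisfying the following conditions.
\begin{enumerate}[\rm (i)]
\item The lift $\tilde f$ is $1$--Lipschitz, and
$\int_S h(\rho\circ f+2)\,dA\le 2\pi(|\chi(S^\circ)|+2)$.
\item $S$ has a triangulation with vertex set $V$ or, if $V=\emptyset$, with one vertex and with $a$ as an edge. Each triangle contains finitely many arcs from a vertex to the opposite edge, called rulings, and every point of $S$ is within distance $1$ of a ruling. The lifts of edges and rulings are mapped to geodesics and are shortened by at most $\eta$.
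\item If $V=\emptyset$, then $a$ has length at most $|a|+\eta$. Consequently, on a lift of $a$, any arc of at most one period has length at most $\eta$ more than the distance between the images of its ends.
\end{enumerate}
\end{prop}

We call $f$ a \emph{ruled wrapping}.

\begin{proof}
Take a triangulation as in (ii). It has at most $2|\chi(S^\circ)|+2$ triangles. If $V=\emptyset$, send the vertex to a point which $a$ moves by less than $|a|+\eta/2$. Map the edges to geodesics. A triangle whose vertices lie on one geodesic segment is coned into that segment, and contributes no area.

For any other triangle, subdivide one side finely, and join the division points to the opposite vertex by geodesics. These are the rulings. Subdivide them so that the triangle is cut into small geodesic triangles $\tau$, each with three distinct vertices. By Lemma \ref{cat}, $\tau$ lies in a $\CAT(-h_\tau)$ ball on which $h_\tau\ge h(\rho+2)$. Let $\tau'$ be its comparison triangle of curvature $-h_\tau$. Reshetnyak's majorization theorem \cite{re} gives a $1$--Lipschitz map from $\tau'$ to this ball which parametrizes the sides by arc length. These maps define $f$. The geodesic homotopy joins it to $f_0$.

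Comparison angles are at least the actual angles. Every vertex of the subdivision other than the three corners is interior to a geodesic made of edges. So the comparison angles sum to at least $2\pi$ at an interior vertex, and to at least $\pi$ at a boundary vertex other than a corner. Euler's formula gives
\[
\sum_\tau h_\tau\operatorname{Area}(\tau')=\sum_\tau(\pi-\text{angle sum of }\tau')\le\pi .
\]
The metrics of the comparison triangles give a possibly degenerate metric on $S$. Add to it a sufficiently small multiple of a fixed Riemannian metric.
\end{proof}

\begin{lemma}\label{level}
Let $f$ be a ruled wrapping and $\varphi$ a $1$--Lipschitz function on $S$ with $\rho\circ f\le\varphi+D$. Given $\e,r_0>0$, some level set $\{\varphi=r\}$ with $r_0\le r\le R$ has length at most $\e r$, where $R$ depends only on $h,D,\e,r_0$ and $\chi(S^\circ)$.
\end{lemma}

Here we tacitly replace $\varphi$ by a close piecewise smooth approximation, and choose $r$ so that the level set is a $1$--manifold transverse to the edges and rulings.

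\begin{proof}
By the coarea formula and Proposition \ref{wrap}(i), the integral
\[
\int_0^\infty h(r+D+3)\operatorname{length}\{\varphi=r\}\,dr
\]
is bounded in terms of $\chi(S^\circ)$. But $\int^\infty r\,h(r+D+3)\,dr=\infty$.
\end{proof}

\section{Compact cores and exhaustions}\label{S3}

For a closed surface $S$, let $\chi_-(S)$ be the sum of $-\chi$ over its non-spherical components. We use three topological theorems on orientable $3$--manifolds.
\begin{enumerate}[\rm (T1)]
\item If the fundamental group is finitely generated, there is a compact core meeting the boundary in any prescribed compact subsurface (Scott, McCullough \cite{mc}).
\item A homology class represented by a map of a closed oriented surface $S$ is represented by an embedded surface $T$ with $\chi_-(T)\le\chi_-(S)$ (Gabai \cite[Corollary 6.18]{ga}).
\item A covering of a compact irreducible manifold which has finitely generated fundamental group is a compact manifold with a closed subset of its boundary removed. This is Simon's conjecture, which follows from \cite{sim}, geometrization and hyperbolic tameness; see \cite[Section 9]{can}, and \cite{so93} for the boundary.
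\end{enumerate}
Fix a compact core $C$ of $M$, and set $\chi_0=-2\chi(C)=-2\chi(M)$.

\begin{prop}\label{exhaust}
Every compact subset of $M$ lies in the interior of a compact connected submanifold $W$ with $\chi_-(\partial W)\le\chi_0$.
\end{prop}

Enlarge the given set to a compact connected submanifold $\mathcal K\supset C$, and triangulate it. After a small ambient isotopy, its $1$--skeleton $G$ is made of geodesic segments. Take a balanced graph $\Delta\supset G$ by Lemma \ref{extend}. Mark a point on each ray, and let $\Delta'\supset G$ be the compact part of $\Delta$ cut off by these points. Choose $D$ so that $B_D$ contains the $2$--neighborhood of $\Delta'$.

For $n>D$, let $U_n$ be an open regular neighborhood of the union of $\Delta$ and a compact connected polyhedron containing $B_n$. We take the polyhedron so large that the image of $\pi_1(B_n\cup\Delta)$ in $\pi_1(U_n)$ equals that of $\pi_1(C)$. The group $\pi_1(U_n\setminus\Delta)$ is finitely generated. Form the covering of $M\setminus\Delta$ associated with its image, and glue $U_n$ to it along the lift of $U_n\setminus\Delta$. Call the result $Y_n$. Let $Z_n\to Y_n$ be the covering associated with $\pi_1(C)$. The projection $p\colon Z_n\to M$ induces an isomorphism of fundamental groups.

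The subset $B_n\cup\Delta$ of $Y_n$ lifts homeomorphically to $Z_n$. We call this its \emph{principal lift}, and we call the other components of the preimage of $B_n\subset Y_n$ \emph{extra sheets}. Every point of $p^{-1}(G)$ lies in the principal lift or in an extra sheet. Let $Z_n^\circ$ be $Z_n$ with the principal lift of $\Delta$ removed. Then $Y_n$, $Z_n$ and $Z_n^\circ$ are partial coverings.

\begin{lemma}\label{sheet}
No closed geodesic in $B_n$ has a closed lift to an extra sheet. For large $n$, every component of $p^{-1}(G)$ other than the principal lift is noncompact.
\end{lemma}

\begin{proof}
Such a closed lift would be freely homotopic in $Z_n$ to the principal lift of the geodesic. Their axes would bound a flat strip in $\widehat Z_n$, contrary to Lemma \ref{cat}.

Since $\pi_1(G)$ and $\pi_1(B_n)$ have the same image in $\pi_1(Y_n)$, a compact component of $p^{-1}(G)$ lies in a finite covering of $B_n$. For large $n$, this contains a closed lift of a multiple of a fixed closed geodesic. So it is not an extra sheet.
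\end{proof}

Apply (T1) to the exterior of $\Delta$ in $Y_n$, prescribing the part of the boundary which surrounds $\Delta'$. Gluing back a neighborhood of $\Delta'$, we obtain an irreducible compact core of $Y_n$ which meets $\Delta$ in $\Delta'$ and has the marked points on its boundary. By (T3), its preimage in $Z_n$ has a manifold compactification. Push the boundary of the compactification slightly inward, keeping it fixed near the principal marked points.

This gives a closed surface $S$ bounding a compact core of $Z_n$ which contains the principal lift of $G$. Thus $\chi_-(S)=\chi_0$. Moreover, $S$ meets the principal lift of $\Delta$ transversely, and exactly in the marked points.

Regard $S$ as a singular surface, and surger it along simple loops until
\begin{equation}\label{incomp}
\text{every simple loop in $S^\circ$ which is contractible in $Z_n^\circ$ bounds a disk in $S^\circ$.}
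\end{equation}
To see that this is possible, note that $Z_n$ is aspherical, so a singular sphere has the same intersection number with all the principal rays. Hence a loop around a marked point is never contractible in $Z_n^\circ$, and a sphere component carries either no marked point or all of them. In the second case it carries at least three. In the first case it is null-homotopic in $Z_n^\circ$, and we discard it. These operations change neither the homology class nor the bound $\chi_-(S)\le\chi_0$.

Now replace each component by a ruled wrapping in $\overline{Z_n^\circ}$ with $\eta=1/n$. Call the resulting map $f_n$.

\begin{lemma}\label{miss}
For large $n$, the image of $f_n$ contains no point over $B_D$ in an extra sheet.
\end{lemma}

\begin{proof}
Suppose that, for infinitely many $n$, a point $x_n$ of a component $S_n$ is mapped to such a point. The topology of $S_n^\circ$ is bounded. The ball of radius $n-D$ about $f_n(x_n)$ lies in the extra sheet, so the distance from $x_n$ to the marked points tends to infinity. We pass to subsequences freely.

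Choose lifts $\tilde x_n$ and $g_n\colon\tilde S_n\to X$ of $x_n$ and $p\circ f_n$ so that $g_n(\tilde x_n)$ converges. For each integer $r$, the loops at $x_n$ of length at most $r$ represent a subset of a fixed finite subset of $\Gamma$. We may assume that this subset is eventually independent of $n$. The union of these subsets is a subgroup $H$.

For large $n$, a homotopy of bounded size in $M$ which starts at the image of a bounded loop near $x_n$ lifts to the extra sheet. This has two consequences. By Lemma \ref{sheet}, $H$ has no axial element, so $\Lambda(H)$ has at most one point by (V2). By \eqref{incomp}, a simple loop of bounded length and at bounded distance from $x_n$ which is trivial in $\Gamma$ bounds a disk in $S_n^\circ$.

We next find unit speed paths $\ell_n$ in $\tilde S_n$, along edges or rulings and passing boundedly near $\tilde x_n$, such that $g_n\circ\ell_n$ converges to a complete geodesic $\ell$. A ruling near $\tilde x_n$ will do unless $\tilde x_n$ stays near one of its ends. In that case an edge will do, unless $\tilde x_n$ stays near a vertex. Such a vertex is unmarked, so it lies on the loop $a$ of Proposition \ref{wrap}. If the length of $a$ stayed bounded, $a$ would represent a fixed nontrivial element of $H$. By Proposition \ref{wrap}(iii), the displacement of this element would attain its minimum in $X$, so it would be axial. Thus the length of $a$ tends to infinity, and its lift is the required path. Moving $x_n$ a bounded distance, we assume $\tilde x_n=\ell_n(0)$.

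Orient $\ell$ so that $\ell(+\infty)\notin\Lambda(H)$. By (V1), there is $c\in(0,1)$ such that, for all large $t$, the ball of radius $ct$ about $\ell(t)$ is disjoint from its nontrivial $H$--translates and from $H\ell(0)$. Let $\varphi=d(x_n,\cdot)$. By the definition of $H$, we have $\varphi(\ell_n(t))\ge ct-1$ for large $n$, uniformly for $t$ in any bounded range of large values.

Apply Lemma \ref{level} with $\e=c/10$ and a large $r_0$, obtaining a level $r\le R$. Set $t_1=2R/c$, and fix $T\gg t_1$. For large $n$, the path $\ell_n|[0,T]$ starts below this level and stays above it after time $t_1$. So it crosses some lift $\tilde b$ of a level curve $b$ an odd number of times, at times in $[r-1,t_1]$.

At a crossing time $t$, the loop $b$ gives an element of $H$ which moves $\ell(t)$ by at most $\e r+1<ct$. This element is trivial. Hence $\tilde b$ is a closed curve bounding a disk $\mathcal D$ which embeds in $S_n^\circ$. The image of $\tilde b$ is within $\e r+1$ of $\ell(t)$, so $\ell_n|[-T,0]$ misses $\tilde b$. Therefore one of the points $\ell_n(\pm T)$ lies in $\mathcal D$.

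Let $B$ be the ball of radius $2\e r+1$ about a point of $\tilde f_n(\tilde b)$. A vertex in $\mathcal D$ is unmarked, so it lies on an arc of a lift of $a$ which is contained in $\mathcal D$ and ends on $\tilde b$. This arc is shorter than a period, since $\mathcal D$ embeds in $S_n$. By Proposition \ref{wrap}(iii), the vertex is mapped into $B$. Since $B$ is convex, all arcs of edges in $\mathcal D$ are mapped into $B$, and then so are all arcs of rulings in $\mathcal D$. But the images of $\ell_n(\pm T)$ are at distance at least $T-t_1-1$ from that of $\ell_n(t)$. This is a contradiction for large $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exhaust}]
Fix a large $n$. Use Lemma \ref{cat} to push $f_n$, and the homotopy leading to it, into $Z_n^\circ$ outside small disks about the marked points. Map these disks into small balls of $Z_n$. By Lemma \ref{miss}, we obtain a singular surface in $Z_n\setminus p^{-1}(G)$.

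This surface bounds a compact $3$--chain, whose local degree is constant on each component of $p^{-1}(G)$. The degree is $1$ on the principal lift. It is $0$ on the other components, because they are noncompact. So the projected surface lies in $M\setminus G$ and bounds a chain of degree $1$ on $G$.

By (T2), there is an embedded surface $T\subset M\setminus G$ with the same property and with $\chi_-(T)\le\chi_0$. Compress $T$ along its circles of intersection with the $2$--simplices of $\mathcal K$, innermost first, and discard the components inside $3$--simplices. Now $T$ misses $\mathcal K$ and bounds a chain of degree $1$ on $\mathcal K$. Let $W$ be the closure of the component containing $\mathcal K$ of the region of positive degree. Then $\partial W$ is a union of components of $T$.
\end{proof}

\section{Proof of tameness}\label{S4}

Let $\Delta_0$ be the union of a closed geodesic and finitely many geodesic loops which are based at one of its points and generate $\Gamma$. This is a compact balanced graph. The manifold $M^\circ=M\setminus\Delta_0$ is irreducible, and it is a partial covering rel.\ $\Delta_0$. A subsurface is \emph{essential} if none of its boundary curves bounds a disk in the ambient surface.

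\begin{lemma}\label{pull}
For each $g$ there is $R$ with the following property. Let $T\subset M^\circ$ be a closed incompressible surface of genus between $2$ and $g$, and $a\subset T$ an essential simple loop which is contractible in $M$. Then there is a connected essential subsurface $P\subset T$ with $\chi(P)<0$ such that $P$ is homotopic in $M^\circ$ into $B_R$, and $a$ is not homotopic in $T$ into $T\setminus P$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for $R=n$ and a pair $(T,a)$ depending on $n$. Take a ruled wrapping $f$ of $T$ with $a$ as an edge. Choose $\eta\le1/n$ so small that each arc of a lift of $a$ of at most one period is mapped within $1/n$ of the geodesic with the same ends.

Some $x\in a$ is mapped to $\Delta_0$. Otherwise $f(a)$ would be a contractible geodesic loop of $M$, hence constant, contrary to incompressibility. Fix a lift $\tilde a$ through a lift $\tilde x$, and let $\Delta_0\subset B_D$.

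Consider a level $r\ge10(D+3)$ of $\rho\circ f$ of length at most $r/10$. Let $P(r)$ be the component of $\{\rho\circ f\le r\}$ containing $x$, together with all disks in $T$ bounded by its boundary curves. It is a disk or an essential subsurface, and it is homotopic in $M^\circ$ into $B_{r+2}$. A level curve which is contractible in $M$ is contractible within distance $r/10$ of its image, hence in $M^\circ$. So the essential boundary curves of $P(r)$ are nontrivial in $\Gamma$. In particular, $a$ is parallel to none of them.

We claim that $a$ is not homotopic into $T\setminus P(r)$. Otherwise, there is a boundary component $\tilde b$ of the lift of $P(r)$ containing $\tilde x$ which separates $\tilde x$ from both ends of $\tilde a$. Let $\alpha$ be the arc of $\tilde a$ through $\tilde x$ cut off by $\tilde b$. The side of $\tilde b$ containing $\tilde x$ is disjoint from its translate by $a$, so $\alpha$ is shorter than a period. Since $a$ is simple, $\alpha$ is disjoint from its translates under the stabilizer of $\tilde b$. So its ends are joined by an arc of $\tilde b$ of length at most $r/10$. Proposition \ref{wrap}(iii) gives $\operatorname{length}(\alpha)\le r/10+1$. But $\alpha$ runs from level $r$ to $\Delta_0$ and back. This proves the claim.

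By Lemma \ref{level}, we can choose such levels $r_1<r_2\le n-2$ so that, as $n\to\infty$, $r_1$ is bounded, $r_2\to\infty$, and the second level has length $o(r_2)$. By the claim and our supposition, $P(r_1)\subset P(r_2)$ are essential annuli. Let $\gamma_n\in\pi_1(M^\circ)$ generate the stabilizer of their lifts containing $\tilde x$.

The maximal arc of $\tilde a$ through $\tilde x$ in either lift is shorter than a period, because $a$ is not homotopic into the annulus. The images of its ends are moved by $\gamma_n$ by at most the length of the corresponding level. Convexity of the displacement, applied to the first arc, shows that $\gamma_n$ moves $y_n=\tilde f(\tilde x)$ a bounded distance. This distance is also bounded away from zero, since $\gamma_n$ is nontrivial in $\Gamma$.

Let $z_n^\pm$ be the images of the ends of the second arc. Choose $z_n$ in the orbit $\langle\gamma_n\rangle z_n^+$ whose distance from $y_n$ is within $1/n$ of the infimum. The three points $z_n^\pm,z_n$ are at distance at least $r_2-D-1$ from $y_n$, and are moved by $o(r_2)$.

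Take an ultralimit of $(\widehat{M^\circ},y_n,\gamma_n)$, with base point $y$ and isometry $\gamma$. By Lemma \ref{cat}, each ball in the limit is $\CAT(\kappa)$ for some $\kappa<0$, so the limit has no flat strips or half-strips. The segments $[y_n,z_n^\pm]$ converge to the halves of a line $\lambda$, and $[y_n,z_n]$ converges to a ray $\tau$. By convexity, $\gamma$ has bounded displacement on $\lambda$ and on $\tau$. Hence $\gamma\lambda=\lambda$, and $\gamma$ translates $\lambda$ nontrivially.

The rays $\tau$ and $\gamma\tau$ are asymptotic. Their angles with $[y,\gamma y]$ equal the angles between $\tau$ and the two halves of $\lambda$, and so sum to at least $\pi$. By \cite[Proposition II.9.3]{bh}, they bound a flat half-strip, which must be degenerate. So $\tau$ passes through $\gamma y$ or $\gamma^{-1}y$. But the choice of $z_n$ gives $d(\tau(t),\gamma^{\pm1}y)\ge t$ for all $t$, a contradiction.
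\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm (i)} implies {\rm (ii)}]
Let $W\supset\Delta_0$ be a compact connected submanifold whose complement has no bounded component. Then $H_1(W)\to H_1(M)$ is surjective and $H_2(W)\to H_2(M)$ is injective. So
\begin{equation}\label{lower}
\chi_-(\partial W)\ge-2\chi(W)\ge\chi_0 .
\end{equation}
Also, $\partial W$ has at most $b_2(M)+1$ components. Since $W$ carries $\Gamma$, each complementary component has connected frontier.

By Proposition \ref{exhaust}, $M$ has an exhaustion by such submanifolds $W_n\subset\Int W_{n+1}$ with $\chi_-(\partial W_n)\le\chi_0$. Any surface homologous to $\partial W_n$ in $M^\circ$ bounds a chain of degree $1$ on $\Delta_0$. It therefore contains the boundary of some $W$ as above. By \eqref{lower}, $\partial W_n$ minimizes $\chi_-$ in its class in $H_2(M^\circ)$, and so does each of its components. These components are homologically nontrivial in $M^\circ$, hence incompressible there.

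The number of complementary components of $W_n$ is eventually constant. Fix an end of $M$. Let $E_n$ be the closure of the component containing it, $T_n=\partial E_n$, and $R_{j,n}=E_j\setminus\Int E_n$ for $j<n$. Passing to a subsequence, all $T_n$ have the same genus. We will show that $E_n$ is a product for large $n$.

Suppose first that the genus is at least $2$. By the characteristic submanifold theorem \cite{js}, $R_{j,n}$ contains a union of $I$--bundles over surfaces of negative Euler characteristic, its \emph{window}, with the following properties. It meets the boundary in essential subsurfaces. Every essential map of $(P\times I,P\times\partial I)$ with $P$ connected and $\chi(P)<0$ is homotopic into it as a map of pairs.

No component of the window has all its horizontal boundary in just one of $T_j,T_n$. For otherwise, replacing the horizontal boundary by the vertical boundary would give a homologous surface with smaller $\chi_-$. So the window is a product running from $T_j$ to $T_n$. For $j<n<m$, the incompressible surface $T_n$ can be isotoped to meet the window of $R_{j,m}$ in horizontal surfaces. The same replacement shows that there is exactly one in each component. Their union lies, up to isotopy, in the windows of both $R_{j,n}$ and $R_{n,m}$.

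By Ramsey's theorem, we may assume that the bases of all windows have the same Euler characteristic and the same number of boundary curves. These inclusions are then equalities up to isotopy. So there is one subsurface $F_n\subset T_n$, possibly empty, in which the windows of all $R_{j,n}$ and all $R_{n,m}$ meet $T_n$. The windows of the $R_{m,m+1}$ with $m\ge n$ fit together to form a properly embedded product $F_n\times[n,\infty)\subset E_n$. Let $U_n$ be the closure of its complement in $E_n$. The frontier $A_n$ of $U_n$ in $M$ deformation retracts to the closure of $T_n\setminus F_n$.

Take $R$ from Lemma \ref{pull}, and $j$ with $B_R\subset W_j$. We claim that $A_n$ is $\pi_1$--injective in $M$ for $n>j$. If not, the Loop Theorem gives an essential simple loop $a\subset T_n\setminus F_n$ which is contractible in $M$. Let $P$ be the subsurface given by Lemma \ref{pull}. A homotopy of $P$ into $W_j$ in $M^\circ$, up to its first arrival at $T_j$, can be reduced to a sequence of essential homotopies, each lying in $R_{j,n}$ or in some $R_{n,m}$. None of these can start and end on $T_n$, by the description of the windows. So there is just one, running from $T_n$ to $T_j$, and $P$ is homotopic in $T_n$ into $F_n$. Then $a$ is homotopic off $P$, a contradiction.

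If the $T_n$ are tori, set $F_n=\emptyset$, $U_n=E_n$ and $A_n=T_n$. The claim holds in this case too. Indeed, a compressible torus bounds a solid torus or lies in a ball. Its compact side would contain $W_n$, making $\Gamma$ cyclic.

The closure of $M\setminus U_n$ is connected and carries $\Gamma$. By the claim and the normal form theorem for graphs of groups, each component of $U_n$ has connected frontier, and this frontier carries its fundamental group. Hence $\pi_1(T_n)\to\pi_1(E_n)$ is surjective. Since $T_n$ and $T_{n+1}$ are incompressible in $M^\circ$, the map $\pi_1(T_n)\to\pi_1(R_{n,n+1})$ is an isomorphism. Stallings' product theorem \cite[Theorem 10.2]{he} gives $R_{n,n+1}\cong T_n\times I$ for every large $n$. So each end of $M$ has a product neighborhood.
\end{proof}

\section{Manifolds which are not tame}\label{S5}

We start with a cyclic covering of a cusped manifold whose fundamental group becomes finitely generated when one long curve in each cusp is killed.

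\begin{lemma}\label{cover}
There is a constant $C_1$ with the following property. For arbitrarily small $\delta>0$, there are a compact orientable hyperbolic $3$--manifold $N$ bounded by horospherical tori, and a closed $1$--form $\alpha$ on $N$ with infinite cyclic period group, satisfying the following conditions.
\begin{enumerate}[\rm (i)]
\item $|\alpha|,|\nabla\alpha|\le C_1\delta$.
\item Each boundary torus has a collar which is a cyclic quotient of
\[
\R/(2\pi/\delta)\Z\times\R\times[3,4],\qquad dv^2+e^{2v}(dt^2+d\theta^2),
\]
with coordinates $(\theta,t,v)$ and with $\partial N$ at $v=3$. On this collar $\alpha=\beta\,dt$, for a constant $\beta\in[4\delta,16\delta]$.
\item For the cyclic covering $\tilde N$ defined by $\alpha$, the group $\pi_1(\tilde N)$ is not finitely generated, but its quotient by the $\theta$--circles is a closed surface group.
\end{enumerate}
\end{lemma}

\begin{proof}
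Cut a closed surface of genus two along a curve $c$ into punctured tori $\Sigma_1,\Sigma_2$. Regard the surface as a fiber of the mapping torus of a pseudo-Anosov map, and let $N_0$ be the exterior of $c$. The monodromy has no periodic curves, so $N_0$ is atoroidal and its interior is hyperbolic of finite volume; see \cite{lm}. Let $\mu$ be the slope of $\partial\Sigma_i$, and write $x$ for the Thurston norm \cite{th}.

The class $[\Sigma_1]+[\Sigma_2]$ is that of a fiber. It has norm $2$ in the mapping torus, and hence norm at least $2$ in $N_0$. Therefore
\[
x(2[\Sigma_1]+[\Sigma_2])\ge 2x([\Sigma_1]+[\Sigma_2])-x([\Sigma_2])\ge3 .
\]
So the union $F$ of two copies of $\Sigma_1$ and one of $\Sigma_2$ minimizes the norm. It has three boundary curves, with algebraic sum $\mu$. Let $\omega_0$ be its dual class, and denote its pullbacks by the same letter.

By residual finiteness, $N_0$ has finite regular coverings in which $\mu$ unwraps with arbitrarily large degree $d$. Fill such a covering along the lifts of $\mu$. For large $d$, the result is hyperbolic by the $2\pi$--theorem and geometrization, and $\omega_0$ extends over it. By Agol \cite[Theorem 5.1]{agf} and \cite{agh}, any nonzero first cohomology class of a closed hyperbolic $3$--manifold lies, in some finite covering, in the closed cone over a fibered face. Let $Q$ be such a covering for $\omega_0$. Let $k_1,\dots,k_l\subset Q$ be the components of the preimage of the core curves. Their exterior $N$ covers $N_0$, say with degree $m$.

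The Thurston norm is multiplicative under finite coverings \cite[Corollary 6.13]{ga}. The preimage of $F$ has $3m/d$ boundary curves, and capping them off in $Q$ produces no spheres. Hence
\[
x_N(\omega_0)=3m,\qquad x_Q(\omega_0)\le 3m-\frac{3m}{d},\qquad \sum_i|\omega_0(k_i)|=\frac md .
\]
It follows that the open condition
\[
x_N(\omega)>x_Q(\omega)+\sum_i|\omega(k_i)|
\]
holds for some rational fibered classes $\omega\in H^1(Q)$ arbitrarily close to $\omega_0$. Such a class is not fibered on $N$. Otherwise the fibers would be bounded by coherently oriented meridians, and capping them off would fiber $Q$ and give equality. By Stallings' fibration theorem \cite[Theorem 11.1]{he}, the kernel of $\omega$ on $\pi_1(N)$ is not finitely generated. This gives (iii).

Realize $N_0$ as a truncated hyperbolic manifold with a cusp collar of width $1$, and fix a flat metric $dt^2+d\theta^2$ on its boundary as in (ii). Represent $\omega_0$ on $N_0$ by a closed form which on the collar is pulled back from a parallel form on this flat torus. That parallel form has some norm $b>0$. If $\omega$ is close enough to $\omega_0$, it has a representative on $N$ of the same type which is as $C^1$--close as we wish to the lifted form. It vanishes on the lifts of $\mu$, and these have a common length $2\pi/\delta$ proportional to $d$. Multiply this representative by $8\delta/b$ to obtain $\alpha$.
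\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm (ii)} implies {\rm (i)}]
Suppose that $\int_0^\infty r\,h(r)\,dr<\infty$. Take $N$ and $\alpha$ from Lemma \ref{cover}, with $\delta$ small. On $\tilde N$ we have $\alpha=du$ for a proper function $u$, and we may assume that $0$ is a regular value. The boundary of $\tilde N$ consists of finitely many open annuli, and we arrange that $u=\beta t$ on their collars. By van Kampen's theorem, some component of $\{u\ge0\}$ or of $\{u\le0\}$ has infinitely generated fundamental group. Changing signs if necessary, we assume that it is a component of $\tilde N_+=\{u\ge0\}$.

The plan is to expand the metric as $u\to\infty$, until each boundary annulus looks like the end of a plane, and then to double along these planes.

\medskip
\noindent\emph{Auxiliary functions.}
Fix a smooth function $\Phi$ on $(-\infty,1]$ which vanishes on $(-\infty,-1]$, with $\Phi''>0$ on $(-1,1]$, $\Phi'(0)=1/2$ and $\Phi'(1)=3/4$. Fix a large constant $C_2$. Call a smooth extension to $\R$ \emph{admissible} if $\Phi'\le1$, $0<\Phi''\le C_2$ and $|\Phi'''|\le C_2$ on $[1,\infty)$. We will choose the extension at the end.

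For $\lambda\in[1/16,1/4]$, choose a smooth $\Psi_\lambda$ with $\Psi_\lambda''>0$ which equals $\Phi$ on $[0,\infty)$ and has the form $\lambda u+c+c'e^{2\lambda u}$ near $-\infty$. On $(-\infty,0]$ we take it independent of the extension, with its first three derivatives bounded uniformly in $\lambda$.

For each boundary annulus, set $\phi(t)=\Phi(\beta t)$ and $\psi(t)=\Psi_{\delta/\beta}(\beta t)$. Then $\psi\le\phi+1$ everywhere, $|\psi-\phi|\le1$ where $u\ge-1$, and $\psi=\phi$ where $u\ge0$. The $k$th derivatives of $\phi$ and $\psi$ are $O(\delta^k)$ for $k=1,2,3$. Here and below, the implied constants do not depend on $\delta$ or on the admissible extension.

\medskip
\noindent\emph{The necks.}
Let $E$ be the plane with coordinate $z=e^{\delta(t+i\theta)}$ and metric $\sigma=e^{2\psi}(dt^2+d\theta^2)$. Near $z=0$ we have $\sigma=\delta^{-2}e^{2c+2c'|z|^2}|dz|^2$. So $\sigma$ is smooth and complete, and its curvature $K_\sigma=-e^{-2\psi}\psi''$ is negative everywhere, including at $z=0$. The function $J=e^\phi$ equals $1$ near $z=0$, and
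\begin{equation}\label{small}
|\nabla J|_\sigma=O(\delta),\qquad J\,|\Hess J|_\sigma=O(\delta^2).
\end{equation}
Indeed, the first quantity is $e^{\phi-\psi}\phi'$. The two eigenvalues of $J\Hess J$ are $e^{2(\phi-\psi)}(\phi''+\phi'^2-\phi'\psi')$ and $e^{2(\phi-\psi)}\phi'\psi'$. All three vanish where $u\le-1$.

Fix a smooth even function $w\ge1$ with $w(s)=e^{|s|}$ for $|s|\ge1$ and $w''\ge c_0w$, where $c_0>0$. Give $E\times\R$ the complete metric
\[
g_1=w(s)^2\sigma+J^2ds^2 .
\]
Take an orthonormal frame with $e_1,e_2$ tangent to $E$. The structure equations show that the plane with unit bivector $\xi\,e_1\wedge e_2+(y_1e_1+y_2e_2)\wedge e_3$ has curvature $K$ given by
\begin{multline*}
J^2K=\frac{J^2K_\sigma-w'^2}{w^2}\,\xi^2-\frac{w''}{w}|y|^2\\
-\frac{J\Hess J(y,y)}{w^2}+\frac{2w'}{w^2}\,\xi\,(J_2y_1-J_1y_2),
\end{multline*}
where the derivatives of $J$ are taken in the corresponding $\sigma$--orthonormal frame. The last term is at most $\frac12(w'/w)^2\xi^2+2|\nabla J|_\sigma^2|y|^2$. By \eqref{small}, for small $\delta$,
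\begin{equation}\label{neck}
J^2K\le-\frac{J^2|K_\sigma|+w'^2/2}{w^2}\,\xi^2-\frac{c_0}{2}|y|^2 .
\end{equation}

Set $v=|s|+\psi-\phi$, which is $-\infty$ on the axis $z=0$. The \emph{neck} is the subset $\{v\le3\}$ of $E\times\R$. It is contractible and is bounded by two open annuli. Near each of them $|s|>1$, so
\[
g_1=e^{2\phi}\bigl[e^{2v}(dt^2+d\theta^2)+(dv+(\phi-\psi)'dt)^2\bigr].
\]

\medskip
\noindent\emph{The manifold.}
Take two copies of $\tilde N$, and join each pair of corresponding boundary annuli by its neck. Call the resulting orientable manifold $M$. Let $\zeta(v)$ be a cutoff function equal to $1$ near $v=3$ and to $0$ near $v=4$. Define a metric $g$ on $M$ to be $g_1$ on the necks,
\[
e^{2\phi}\bigl[e^{2v}(dt^2+d\theta^2)+(dv+\zeta(v)(\phi-\psi)'dt)^2\bigr]
\]
on the collars, and $e^{2\Phi(u)}$ times the hyperbolic metric on the rest of the two copies of $\tilde N$. This metric is smooth. It is complete, since $g_1$ is complete and $\Phi\ge0$. Extend $u$ over the necks as $\beta t$, with $u=-\infty$ on the axes.

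The necks kill the $\theta$--circles. So $\pi_1(M)$ is the free product of two closed surface groups and a free group of finite rank.

On the other hand, $\{u=0\}$ is a closed surface in $M$. The region $\{u\ge0\}$ is the double of $\tilde N_+$ along $\partial\tilde N\cap\tilde N_+$, and so it retracts onto $\tilde N_+$. Thus the complement of a closed surface in $M$ has a component with infinitely generated fundamental group. Therefore $M$ is not topologically tame.

\medskip
\noindent\emph{The curvature.}
On each copy of $\tilde N$, the metric $e^{-2\Phi(u)}g$ is within $O(\delta)$ of the hyperbolic metric in the $C^2$ sense. The gradient and Hessian of $\Phi(u)$ are $O(\delta)$. So $K=e^{-2\Phi(u)}(-1+O(\delta))$ there.

Now fix a small $\delta$. On a neck, $J^2|K_\sigma|=\beta^2\Phi''(u)$ where $u\ge0$, and $\{u\le0\}$ is a compact disk in $E$. Together with \eqref{neck}, this gives $c_1>0$, independent of the admissible extension, such that
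\begin{equation}\label{decay}
K\le-c_1\ \text{ on }\{u\le0\},\qquad K\le-c_1\Phi''(u)e^{-2\Phi(u)}\ \text{ on }\{u\ge0\}.
\end{equation}
The same formulas show that $K$ is bounded below, and that $e^{\Phi(u)}$ is $1$--Lipschitz on $M$.

Choose $\kappa>0$ with $\kappa^2h(0)\le c_1$, and set $h_1(r)=\kappa^2h(\kappa r)$. The function $m(x)=e^{2x}h_1(e^x)$ is integrable and satisfies $m(x)\le e^2\int_{x-1}^xm$. Convolution with a suitable bump function therefore gives a smooth integrable $m_1\ge m$ such that $m_1$ and $m_1'$ tend to $0$ as $x\to\infty$.

Extend $\Phi$ by an equation $\Phi'=\Theta(\Phi)$, where $\Theta$ is increasing, $\Theta\le1$, and $\Theta'=2m_1/c_1$ for large arguments. Starting this last condition late enough, we can make the extension admissible. Since $\Phi''=\Theta'\Theta\ge\Theta'/2$, there is $u_1$ such that
\[
c_1\Phi''(u)e^{-2\Phi(u)}\ge h_1(e^{\Phi(u)})\qquad(u\ge u_1).
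\]

Finally, choose $D\ge1$ so large that $h_1(D)\le c_1\Phi''e^{-2\Phi}$ on $[0,u_1]$. Take a base point $o$ at distance at least $D$ from $\{u\ge-1\}$. On $\{u\ge0\}$ we then have $d(o,\cdot)\ge D+e^{\Phi(u)}-1$. By \eqref{decay}, $K\le-h_1(d(o,\cdot))$ on all of $M$. Thus $\kappa^2g$ is a complete metric of bounded curvature satisfying \eqref{curv}, on a manifold which has finitely generated fundamental group and is not topologically tame.
\end{proof}

\end{document}
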